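\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Db}{\operatorname{D^b}}
\newcommand{\Modfd}{\operatorname{Mod^{fd}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
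\newtheorem{remark}[lemma]{Remark}

\title{Admissible 1-Calabi-Yau Subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, over a perfect field, the 1-Calabi-Yau categories which are admissible in a triangulated category with a bounded $t$-structure. No compatibility between the subcategory and the $t$-structure is assumed. This extends van Roosmalen's classification of abelian 1-Calabi-Yau categories. In particular, over an algebraically closed field of any characteristic, every connected admissible 1-Calabi-Yau subcategory of the derived category of a smooth projective variety is the derived category of an elliptic curve. This answers a question of Kuznetsov.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the \emph{admissible 1-Calabi-Yau subcategories} of triangulated categories with a bounded $t$-structure. A Hom-finite triangulated category over a field $k$ is called $d$-Calabi-Yau if there are natural isomorphisms $\Hom(X,Y)\cong\Hom(Y,X[d])^*$. A triangulated subcategory is called admissible if its inclusion has both adjoints.

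We will prove the following (Theorem \ref{theorem:Main} in the text).

\begin{theorem}\label{theorem:Intro}
Let $k$ be a perfect field, let $\cD$ be a triangulated category with a bounded $t$-structure, and let $\cC\subseteq\cD$ be a connected admissible subcategory which is 1-Calabi-Yau. Then $\cC$ is triangle equivalent to the bounded derived category of one of the following.
\begin{enumerate}
\item The finite dimensional $\Delta[[t]]$-modules, for a finite dimensional division algebra $\Delta$.
\item The coherent modules over an Azumaya algebra on a smooth projective curve of genus one over a finite extension of $k$.
\end{enumerate}
For algebraically closed $k$ these are $\Modfd k[[t]]$ and $\coh E$, with $E$ an elliptic curve.
\end{theorem}

When $k$ is algebraically closed and $\cC=\cD=\Db\cA$ for an abelian category $\cA$, this is the main theorem of van Roosmalen \cite{vR08}, which is an ingredient of our proof. His later classifications \cite{vR12,vR16} allow more general Serre functors, but they too start from a hereditary abelian category. In Theorem \ref{theorem:Intro} no abelian category is given inside $\cC$, and the main task is to find one.

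The motivation comes from geometry, where Calabi-Yau categories arise as components of semiorthogonal decompositions. Kuznetsov conjectured that such components have non-negative dimension, and asked for their classification in dimensions zero and one \cite[Conjecture 5.6 and the discussion after Conjecture 5.8]{Kuz19}. Our results give the answer.

\begin{corollary}\label{corollary:Intro}
Let $X$ be a smooth proper variety over an algebraically closed field of any characteristic, and let $\cC\subseteq\Db\coh X$ be a connected admissible $d$-Calabi-Yau subcategory with $d\le1$. Then either $d=0$ and $\cC$ is the derived category of a point, or $d=1$ and $\cC$ is the derived category of an elliptic curve.
\end{corollary}

The closest earlier result is due to Brav, Gao and Wang \cite{BGW}. Using topological Hochschild homology, they settle the case $d\le0$ for all smooth proper dg categories in characteristic zero, and over perfect fields of positive characteristic if the Hodge-to-de Rham spectral sequence degenerates. For $d=1$ they obtain bounds on Hochschild (co)homology and tensor indecomposability, but not a classification. Bounded $t$-structures on several other kinds of admissible subcategories are constructed by Kuznetsov, Liu and Perry in \cite{KLP}. Noncommutative curves of genus one over perfect fields are studied by Kussin in \cite{Kussin}.

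\medskip

The proof runs as follows. Let $L$ and $R$ be the left and right adjoints of the inclusion of $\cC$. The Calabi-Yau property implies that every $Y\in\cC$ is a direct summand of $L\tau_{\le0}Y\oplus R\tau_{\ge1}Y$ (Proposition \ref{proposition:Summand}). This excludes paths of length two, through indecomposable objects of $\cC$, from $\cD^{\le0}$ to $\cD^{\ge1}$.

To exclude longer paths, we show that in any Ext-finite Krull-Schmidt triangulated category a path can be shortened to length two, at the cost of shifting its end (Proposition \ref{proposition:Shorten}). Shortening of paths is familiar for hereditary categories (see \cite[\S2]{vR16}). Paths and cones are also the tools with which Happel and Zacharia \cite{HZ} show that algebras of finite strong global dimension are piecewise hereditary.

Ringel's construction of $t$-structures from paths \cite{CR,Hubery} then gives $\cC\simeq\Db\cH$ with $\cH$ hereditary (Theorem \ref{theorem:Heart}). Up to this point the field is arbitrary. We conclude by applying \cite{vR08} over the algebraic closure and using Galois descent.

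Two cases are not settled here. Over an imperfect field we obtain the reduction to abelian 1-Calabi-Yau categories, but no list. We also do not treat smooth proper dg categories which come without any embedding; see Remark \ref{remark:Open}.

\section{Preliminaries}

We fix a field $k$, which is arbitrary until \S\ref{subsection:Scalars}, and write $(-)^*$ for the $k$-dual. Categories are $k$-linear and essentially small. Subcategories are full and closed under isomorphisms. An abelian or triangulated category is \emph{connected} if it is non-zero and is not a product of two non-zero abelian, respectively triangulated, categories. A triangulated category is \emph{Ext-finite} if $\sum_{i\in\bZ}\dim\Hom(X,Y[i])<\infty$ for all $X,Y$.

A \emph{path} of length $r\ge0$ from $X$ to $Y$ is a sequence of indecomposable objects $X=X_0,X_1,\dots,X_r=Y$ with $\Hom(X_{i-1},X_i)\neq0$ for all $i$.

\subsection{Calabi-Yau categories}
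In the definition of a $d$-Calabi-Yau category we only ask that the isomorphisms be natural in both variables. No enhancement is needed.

An \emph{abelian 1-Calabi-Yau category} is a Hom-finite abelian category $\cH$ with natural isomorphisms $\Hom(X,Y)\cong\Ext^1(Y,X)^*$. Equivalently, $\Db\cH$ is 1-Calabi-Yau (see \cite{RVdB,vR08}). Such a category is hereditary.

\begin{theorem}[van Roosmalen \cite{vR08}]\label{theorem:vR}
Let $k$ be algebraically closed. A connected abelian 1-Calabi-Yau category is either equivalent to $\Modfd k[[t]]$, or derived equivalent to $\coh E$ for an elliptic curve $E$.
\end{theorem}

\subsection{$t$-structures}
A $t$-structure $(\cD^{\le0},\cD^{\ge0})$ on $\cD$ in the sense of \cite{BBD} is \emph{bounded} if each object lies in some $\cD^{\ge a}\cap\cD^{\le b}$. In this case idempotents split in $\cD$ \cite{LC}. The $t$-structure is \emph{split} if each object is the direct sum of an object of $\cD^{\le0}$ and an object of $\cD^{\ge1}$.

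The next result goes back to Ringel. It is proved in \cite{CR} for algebraic triangulated categories and in \cite[Corollary 1.2 and \S3]{Hubery} in general.

\begin{theorem}\label{theorem:Hubery}
For an additive subcategory $\cH$ of a triangulated category $\cT$, the following are equivalent.
\begin{enumerate}
\item $\cH$ is the heart of a split bounded $t$-structure.
\item $\Hom(\cH,\cH[-n])=0$ for $n>0$, and each object of $\cT$ is a finite direct sum of shifts of objects of $\cH$.
\item $\cH$ is hereditary abelian, and its inclusion extends to a triangle equivalence $\Db\cH\simeq\cT$.
\end{enumerate}
\end{theorem}

The equivalence in (3) is given by the canonical maps on $\Hom$ and $\Ext^1$, so it is $k$-linear.

\subsection{Admissible subcategories}
Let $\cC\subseteq\cD$ be admissible. The left and right adjoints $L,R\colon\cD\to\cC$ of the inclusion are triangle functors. For $M\in\cD$ we denote the counit and the unit by
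\[ RM\xrightarrow{\ \epsilon_M\ }M\xrightarrow{\ \eta_M\ }LM. \]

\begin{lemma}\label{lemma:KS}
If $\cD$ has a bounded $t$-structure and $\cC$ is $d$-Calabi-Yau, then $\cC$ is Ext-finite and Krull-Schmidt.
\end{lemma}

\begin{proof}
An object $M$ lies in $\cC$ if and only if $\epsilon_M$ is invertible, so $\cC$ is closed under direct summands in $\cD$. Thus idempotents split in the Hom-finite category $\cC$, which is therefore Krull-Schmidt. Boundedness gives $\Hom(X,Y[i])=0$ for $i\ll0$, and duality then gives the same for $i\gg0$.
\end{proof}

\subsection{Elliptic curves}
Let $E$ be an elliptic curve over an algebraically closed field. Every indecomposable coherent sheaf $F$ is semi-stable for the slope $\mu(F)=\deg F/\rk F\in\bQ\cup\{\infty\}$ (see \cite{Atiyah} or \cite[\S2]{vR08}). By Riemann-Roch and Serre duality,
\begin{equation}\label{equation:RR}
\dim\Hom(F,G)-\dim\Hom(G,F)=\rk F\deg G-\deg F\rk G.
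\end{equation}
The \emph{phase} of an indecomposable object $F[n]$ of $\Db\coh E$ is the pair $\phi(F[n])=(n,\mu(F))$. We order phases lexicographically.

\begin{lemma}\label{lemma:Phase}
Let $\gamma$ be an additive, not necessarily linear, autoequivalence of $\Db\coh E$. If $X$ is indecomposable and $\gamma^mX\cong X$ for some $m>0$, then $\phi(\gamma X)=\phi(X)$.
\end{lemma}

\begin{proof}
By semi-stability, phases do not decrease along a path. By (\ref{equation:RR}), a path of constant phase can be reversed. For indecomposable sheaves $F,G$, the same formula gives $\Hom(F,G)\ne0$ if $\mu(F)<\mu(G)$. Moreover $F,P[1],G[1]$ is a path whenever $P$ is a line bundle of sufficiently negative degree.

Hence $\phi(X)<\phi(Y)$ if and only if there is a path from $X$ to $Y$ and none from $Y$ to $X$. This relation is preserved by $\gamma$. If $\phi(\gamma X)\ne\phi(X)$, the sequence $\phi(\gamma^iX)$ is therefore strictly monotone, which is impossible.
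\end{proof}

\section{Paths}

In this section $\cC$ is any Ext-finite Krull-Schmidt triangulated category. Our aim is to replace an arbitrary path by one of length two. We begin with a standard observation.

\begin{lemma}\label{lemma:Middle}
Let $A\xrightarrow{u}Z\to B\to A[1]$ be a triangle with $A,B$ indecomposable and $Z\not\cong A\oplus B$. Then $\Hom(A,Z')\ne0$ and $\Hom(Z',B)\neq0$ for every indecomposable summand $Z'$ of $Z$.
\end{lemma}

\begin{proof}
If $\Hom(Z',B)=0$, the inclusion $Z'\to Z$ equals $us$ for some $s\colon Z'\to A$. Then $s$ is a split monomorphism, and hence invertible. So $u$ is a split monomorphism and $Z\cong A\oplus B$. The other statement is dual.
\end{proof}

\begin{lemma}\label{lemma:Cover}
Let $\cU$ and $\cV$ be additive subcategories of $\cC$ which are closed under extensions, with $\cU[1]\subseteq\cU$. Suppose that each indecomposable object lies in $\cU$ or in $\cV$. Then $\Hom(A,B)=0$ for all indecomposable objects $A\notin\cV$ and $B\notin\cU$.
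\end{lemma}

\begin{proof}
Call a pair $(A,B)$ of indecomposables \emph{bad} if $A\notin\cV$, $B\notin\cU$ and $\Hom(A,B)\ne0$. Suppose that there is a bad pair. Let $G$ be the direct sum of its two members, and let $\cT$ be the thick subcategory generated by $G$. For $Z\in\cT$ put
\[ \ell(Z)=\sum_{i\in\bZ}\dim\Hom(G,Z[i]). \]
The function $\ell$ is additive on direct sums, subadditive on triangles, and positive on non-zero objects of $\cT$. Choose a bad pair $(A,B)$ in $\cT$ with $\ell(A)+\ell(B)$ minimal. All objects constructed below lie in $\cT$.

Complete a non-zero map $g\colon A\to B$ to a triangle
\[ K\xrightarrow{\ a\ }A\xrightarrow{\ g\ }B\longrightarrow K[1]. \]
By hypothesis we can write $K=K_1\oplus K_2$ with $K_1\in\cU$ and $K_2\in\cV$. Let $a_1,a_2$ be the components of $a$, and put $I=\cone(a_1)$ and $W=\cone(a_2)$. Since $ga_1=0$ and $g\ne0$, the map $a_1$ is not invertible. Thus $I\neq0$.

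The definition of $W$ and the octahedral axiom for $K_2\to K\to A$ give triangles
\[ K_2\to A\to W\to K_2[1],\qquad W\to B\to K_1[1]\to W[1]. \]
The first shows that $W\notin\cV$, and the second that $W\notin\cU$. So $W$ has indecomposable summands $W_1\notin\cV$ and $W_2\notin\cU$. They are not isomorphic, because $W_1\in\cU$. Hence $W_1\oplus W_2$ is a summand of $W$.

Next, factor $a$ as
\[ K_1\oplus K_2\xrightarrow{\ a_1\oplus a_2\ }A\oplus A\xrightarrow{\ (1,1)\ }A. \]
The cones of these two maps are $I\oplus W$ and $A[1]$, so the octahedral axiom gives a triangle
\begin{equation}\label{equation:IW}
A\longrightarrow I\oplus W\longrightarrow B\longrightarrow A[1].
\end{equation}
Its middle term has at least three indecomposable summands. By Lemma \ref{lemma:Middle}, both $(W_1,B)$ and $(A,W_2)$ are bad. Minimality gives $\ell(W_1)\ge\ell(A)$ and $\ell(W_2)\ge\ell(B)$. Now (\ref{equation:IW}) yields
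\[ \ell(A)+\ell(B)\ge\ell(I)+\ell(W)>\ell(W_1)+\ell(W_2)\ge\ell(A)+\ell(B), \]
a contradiction.
\end{proof}

\begin{proposition}\label{proposition:Shorten}
If there is a path from $X$ to $Y$, then there are an indecomposable object $Z$ and an integer $n\ge0$ such that $\Hom(X,Z)\ne0$ and $\Hom(Z,Y[-n])\neq0$.
\end{proposition}

\begin{proof}
We use induction on the length of the path $X_0,\dots,X_r$. For $r=0$ take $Z=X$. For $r>0$, the induction hypothesis gives a path $X,A,B$ with $B=X_{r-1}[-m]$ and $m\ge0$. Put
\begin{align*}
\cU&=\{Z\in\cC\mid\Hom(Z,Y[-n])=0\text{ for all }n\ge0\},\\
\cV&=\{Z\in\cC\mid\Hom(X,Z)=0\}.
\end{align*}
Both subcategories are closed under extensions, and $\cU[1]\subseteq\cU$. We have $A\notin\cV$, $B\notin\cU$ and $\Hom(A,B)\ne0$. By Lemma \ref{lemma:Cover}, some indecomposable $Z$ lies in neither $\cU$ nor $\cV$, as required.
\end{proof}

\section{Classification}

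From now on, $\cD$ is a triangulated category with a bounded $t$-structure, and $\cC\subseteq\cD$ is an admissible $d$-Calabi-Yau subcategory with $d\le1$. We first show that $\cC$ is the derived category of a hereditary category. We then carry Theorem \ref{theorem:vR} over to perfect fields, and combine the two results.

\subsection{A split $t$-structure on $\cC$}
The truncation functors of $\cD$ need not preserve $\cC$. The following proposition serves as a substitute.

\begin{proposition}\label{proposition:Summand}
Let $Y\in\cC$, and let $M\xrightarrow{p}Y\to N\to M[1]$ be a triangle with $M\in\cD^{\le0}$ and $N\in\cD^{\ge1}$. Then $Y$ is a direct summand of $LM\oplus RN$.
\end{proposition}

\begin{proof}
Apply $R$, and identify $RY$ with $Y$ by $\epsilon_Y$. This gives a triangle in $\cC$,
\begin{equation}\label{equation:R}
RN[-1]\xrightarrow{\ \delta\ }RM\xrightarrow{\ u\ }Y\xrightarrow{\ v\ }RN,\qquad u=p\epsilon_M.
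\end{equation}
By adjunction, $p=p'\eta_M$ for a map $p'\colon LM\to Y$. Put $j=\eta_M\epsilon_M\colon RM\to LM$, so that $p'j=u$.

We claim that $j\delta=0$. Let $g\colon LM\to RN[d-1]$ be any map. Since $d\le1$, we have $N[d-1]\in\cD^{\ge1}$, and so the composite
\[ M\xrightarrow{\ \eta_M\ }LM\xrightarrow{\ g\ }RN[d-1]\xrightarrow{\ \epsilon_N[d-1]\ }N[d-1] \]
vanishes. Hence $\epsilon_N[d-1]\circ gj=0$. As the source of $gj$ lies in $\cC$, adjunction gives $gj=0$. We have shown that the map
\[ -\circ j\colon\Hom(LM,RN[d-1])\longrightarrow\Hom(RM,RN[d-1]) \]
is zero. By the Calabi-Yau property of $\cC$, its dual is the map
\[ j\circ-\colon\Hom(RN[-1],RM)\longrightarrow\Hom(RN[-1],LM). \]
This map is therefore zero as well, which proves the claim.

By the claim and (\ref{equation:R}), we have $j=su$ for some $s\colon Y\to LM$. Then $(1_Y-p's)u=u-p'j=0$, so $1_Y-p's=rv$ for some $r\colon RN\to Y$. Thus $1_Y=p's+rv$ factors through $LM\oplus RN$.
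\end{proof}

\begin{corollary}\label{corollary:NoPath}
There is no path in $\cC$ from an object $U\in\cC\cap\cD^{\le0}$ to an object $V\in\cC\cap\cD^{\ge1}$.
\end{corollary}

\begin{proof}
Suppose there is one. By Lemma \ref{lemma:KS} and Proposition \ref{proposition:Shorten}, there is an indecomposable $Y\in\cC$ with $\Hom(U,Y)\ne0$ and $\Hom(Y,V[-n])\ne0$ for some $n\ge0$. By Proposition \ref{proposition:Summand} and the Krull-Schmidt property, $Y$ is a summand of $LM$ or of $RN$, where $M\in\cD^{\le0}$ and $N\in\cD^{\ge1}$. Both cases are impossible, because
\[ \Hom(LM,V[-n])\cong\Hom(M,V[-n])=0,\qquad\Hom(U,RN)\cong\Hom(U,N)=0.\qedhere \]
\end{proof}

\begin{theorem}\label{theorem:Heart}
Over any field, $\cC$ has a split bounded $t$-structure such that $\cC\cap\cD^{\le0}\subseteq\cC^{\le0}$ and $\cC\cap\cD^{\ge0}\subseteq\cC^{\ge0}$. Its heart $\cH$ satisfies $\cC\simeq\Db\cH$. Moreover:
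\begin{enumerate}
\item if $d<0$, then $\cC=0$;
\item if $d=0$, then $\cH$ is semisimple;
\item if $d=1$, then $\cH$ is an abelian 1-Calabi-Yau category.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cC^{\le0}$ consist of the finite direct sums of indecomposables which can be reached from $\cC\cap\cD^{\le0}$ by a path in $\cC$. Let $\cC^{\ge1}$ consist of the finite direct sums of the other indecomposables. By construction $\Hom(\cC^{\le0},\cC^{\ge1})=0$, and each object of $\cC$ is a direct sum of objects of these two subcategories. Shifting paths shows that $\cC^{\le0}[1]\subseteq\cC^{\le0}$, and hence $\cC^{\ge1}[-1]\subseteq\cC^{\ge1}$. So we have a split $t$-structure.

Paths of length zero give $\cC\cap\cD^{\le0}\subseteq\cC^{\le0}$, and Corollary \ref{corollary:NoPath} gives $\cC\cap\cD^{\ge1}\subseteq\cC^{\ge1}$. Since the $t$-structure on $\cD$ is bounded, so is the one on $\cC$. Theorem \ref{theorem:Hubery} now shows that $\cC\simeq\Db\cH$.

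Let $X,Y\in\cH$. If $d<0$, then $\End X\cong\Hom(X,X[d])^*=0$, so $\cH=0$. If $d=0$, then $\Ext^1(X,Y)\cong\Hom(Y[1],X)^*=0$, so every indecomposable object of $\cH$ is simple. If $d=1$, then $\Hom(X,Y)\cong\Ext^1(Y,X)^*$ naturally.
\end{proof}

For algebraically closed $k$, Theorem \ref{theorem:Intro} already follows from Theorems \ref{theorem:Heart} and \ref{theorem:vR}. The next two subsections are only needed for other fields.

\subsection{Extension of scalars}\label{subsection:Scalars}
For the rest of the paper $k$ is perfect, and $\Gamma=\Gal(\bar k/k)$. Let $\cH$ be an abelian 1-Calabi-Yau category.

For a field $k\subseteq l\subseteq\bar k$, let $\cH_l$ be the category of pairs $(X,e)$, where $X\in\cH$ and $e\in\End(X)\otimes_kl$ is an idempotent, with morphism spaces $e'(\Hom(X,X')\otimes_kl)e$. We write $X_l=(X,1)$. For $l=\bar k$ we use the notation $\bar\cH$ and $\bar X$.

\begin{lemma}\label{lemma:Scalars}
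The category $\bar\cH$ is abelian 1-Calabi-Yau over $\bar k$. The functor $X\mapsto\bar X$ is exact, and $\Ext^i(\bar X,\bar Y)=\Ext^i(X,Y)\otimes_k\bar k$ for $i=0,1$.
\end{lemma}

\begin{proof}
Let $l/k$ be finite. Sending $(X,e)$ to the image of $e$ on $X\otimes_kl$ is a fully faithful functor from $\cH_l$ to the abelian category of objects of $\cH$ with an $l$-action. It is an equivalence: for such an object $Y$, the map $Y\otimes_kl\to Y$ has an $l$-linear section, since $l/k$ is separable.

The functor $-\otimes_kl$ and its right adjoint, which forgets the action, are both exact. Hence $\Ext^1(X_l,Y_l)=\Ext^1(X,Y)\otimes_kl$. Now $\bar\cH$ is the filtered union of the $\cH_l$ along exact functors, so it is abelian and the formulas for $\Ext^i$ hold. The duality of $\cH$ extends $\bar k$-linearly to the objects $\bar X$, and by naturality to their summands.
\end{proof}

The group $\Gamma$ acts on $\bar\cH$ by semilinear automorphisms, through the factor $\bar k$. It fixes the objects $\bar X$, and every object or morphism of $\bar\cH$ is fixed by an open subgroup.

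\begin{lemma}\label{lemma:Conjugate}
If $X\in\cH$ is indecomposable, then the indecomposable summands of $\bar X$ form a single $\Gamma$-orbit, up to isomorphism. If $\cH$ is connected, then $\cH$ is linear and 1-Calabi-Yau over a finite extension $k'$ of $k$ such that the extension of $\cH$ from $k'$ to $\bar k$ is connected.
\end{lemma}

\begin{proof}
Let $\Delta=\End X/\rad\End X$. The isomorphism classes of indecomposable summands of $\bar X$ correspond to the simple factors of the semisimple algebra $\Delta\otimes_k\bar k$. These correspond to the embeddings of the centre of $\Delta$ in $\bar k$, which $\Gamma$ permutes transitively.

Thus each indecomposable of $\cH$ determines a finite orbit of connected components of $\bar\cH$. Every component occurs in this way, and two indecomposables with a non-zero map between them determine the same orbit. So if $\cH$ is connected, the set $I$ of components of $\bar\cH$ is one finite orbit.

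The algebra $\bar k^I$ acts centrally and $\Gamma$-equivariantly on $\bar\cH$. Its invariants form a finite field extension $k'$ of $k$ which acts centrally on $\cH$, and $k'\otimes_k\bar k=\bar k^I$. Extending $\cH$ along an embedding $k'\to\bar k$ therefore gives one component of $\bar\cH$. Finally, the trace $k'\to k$ identifies the $k'$-dual of a $k'$-vector space naturally with its $k$-dual, so $\cH$ is 1-Calabi-Yau over $k'$.
\end{proof}

\subsection{Descent}
We treat the two cases of Theorem \ref{theorem:vR} in turn. Let $\cH$ be a connected abelian 1-Calabi-Yau category.

\begin{proposition}\label{proposition:Tube}
If $\bar\cH\simeq\Modfd\bar k[[t]]$, then $\cH\simeq\Modfd\Delta[[t]]$ for a finite dimensional division algebra $\Delta$.
\end{proposition}

\begin{proof}
As $X\mapsto\bar X$ is exact and faithful, all objects of $\cH$ have finite length. For non-isomorphic simple objects we have $\Ext^1(S,S')\cong\Hom(S',S)^*=0$. By connectedness, there is only one simple object $S$. Put $\Delta=\End S$. Naturality of the duality and the reduced trace give isomorphisms of $\Delta$-bimodules $\Ext^1(S,S)\cong\Delta^*\cong\Delta$.

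By Gabriel's description of length categories \cite{Gab62,Gab73}, $\cH$ is the category of finite length discrete modules over a pseudocompact local algebra $\Lambda$. Its radical $J$ satisfies $\Lambda/J=\Delta$, and the bimodule $J/J^2$ (with $J^2$ the closed square) is $\Delta$-dual to $\Ext^1(S,S)$. Thus $J/J^2\cong\Delta$.

Since $\Delta$ is separable, the algebra map $\Lambda\to\Delta$ splits, and then so does the bimodule map $J\to J/J^2$. This gives a surjection $\Delta[[t]]\to\Lambda$. If its kernel were non-zero, $\Lambda$ would be a non-zero projective object of $\cH$, contradicting $\Ext^1(\Lambda,\Lambda)\cong(\End\Lambda)^*$.
\end{proof}

\begin{proposition}\label{proposition:Curve}
If $\Db\bar\cH\simeq\Db\coh E$ for an elliptic curve $E$ over $\bar k$, then $\Db\cH\simeq\Db\coh(C,\cB)$, where $C$ is a curve over $k$ with $C_{\bar k}\cong E$ and $\cB$ is an Azumaya algebra on $C$.
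\end{proposition}

\begin{proof}
We first descend the standard heart. Identify $\Db\bar\cH$ with $\Db\coh E$. By Lemma \ref{lemma:Scalars}, we have $\Hom(\bar X,\bar Y)=\Hom(X,Y)\otimes_k\bar k$ for all $X,Y\in\Db\cH$. Put
\[ \cA=\{X\in\Db\cH\mid\bar X\in\coh E\}, \]
so that $\Hom(\cA,\cA[-n])=0$ for $n>0$. If $X\in\Db\cH$ is indecomposable, then all indecomposable summands of $\bar X$ have the same phase, by Lemmas \ref{lemma:Conjugate} and \ref{lemma:Phase}. So $X$ lies in a shift of $\cA$. By Theorem \ref{theorem:Hubery}, $\cA$ is abelian and $\Db\cA\simeq\Db\cH$.

Every indecomposable sheaf on $E$ is a summand of $\bar X$ for some indecomposable $X$, which then lies in $\cA$. Hence $\bar\cA\simeq\coh E$. Applied to $\cO_E$, the same remark provides $V\in\cA$ such that $\bar V$ is a non-zero vector bundle.

Next we descend the curve. Recall from \cite{Gab62} how $E$ is recovered from $\coh E$. The closed points are the isomorphism classes of simple objects. For a non-empty open set $U$, the category $\coh U$ is the quotient of $\coh E$ by the Serre subcategory generated by the points outside $U$, and $\cO_E(U)$ is its centre. So the action of $\Gamma$ on $\bar\cA$ induces a semilinear action on the scheme $E$. For $X,Y\in\cA$ it also makes the sheaf
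\[ \mathcal{H}om(\bar X,\bar Y)\colon\ U\longmapsto\Hom_{\coh U}(\bar X,\bar Y) \]
equivariant, compatibly with composition.

Orbits of closed points are finite, so their complements form a cover of $E$ by $\Gamma$-stable affine open sets $U$. A morphism in $\coh U$ is represented by a finite diagram in $\bar\cA$, and is thus fixed by an open subgroup of $\Gamma$. The same then holds for the elements of $\cO_E(U)\subseteq\End_{\coh U}(\bar V)$. All these actions are therefore continuous, and Galois descent applies. We obtain a curve $C$, an algebra $\cB$ on $C$, and a functor $\Phi\colon\cA\to\coh(C,\cB)$ to right $\cB$-modules, with
\[ C_{\bar k}=E,\qquad\cB_{\bar k}=\mathcal{E}nd(\bar V),\qquad\Phi(X)_{\bar k}=\mathcal{H}om(\bar V,\bar X). \]
In particular $\cB$ is Azumaya.

The functor $\mathcal{H}om(\bar V,-)\colon\coh E\to\coh(E,\cB_{\bar k})$ is a Morita equivalence. So $\Phi$ induces bijections on morphisms after tensoring with $\bar k$, and is fully faithful. If $F\in\coh(C,\cB)$, then $F_{\bar k}$ is a summand of $\Phi(X)_{\bar k}$ for some $X\in\cA$. Thus $1_F$ lies in the image of the composition map
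\[ \Hom(\Phi X,F)\otimes_k\Hom(F,\Phi X)\longrightarrow\End F \]
after tensoring with $\bar k$, and hence already over $k$. So $F$ is a summand of some $\Phi(X^{\oplus n})$. Since idempotents split in $\cA$, the functor $\Phi$ is an equivalence.
\end{proof}

\subsection{Classification up to triangle equivalence}
We can now assemble the proof of the main result.

\begin{theorem}\label{theorem:Main}
Let $k$ be perfect, and let $\cC$ be a connected admissible 1-Calabi-Yau subcategory of a triangulated category with a bounded $t$-structure. Then $\cC$ is triangle equivalent to
\begin{enumerate}
\item $\Db\Modfd\Delta[[t]]$, for a finite dimensional division algebra $\Delta$, or
\item $\Db\coh(C,\cB)$, for a smooth projective geometrically connected curve $C$ of genus one over a finite extension of $k$, and an Azumaya algebra $\cB$ on $C$.
\end{enumerate}
All these categories occur. If $k$ is algebraically closed, one may take $\Delta=k$ and $\cB=\cO_C$.
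\end{theorem}

\begin{proof}
By Theorem \ref{theorem:Heart}, $\cC\simeq\Db\cH$ for an abelian 1-Calabi-Yau category $\cH$, which is connected because $\cC$ is. For algebraically closed $k$ we conclude by Theorem \ref{theorem:vR}. In general, Lemma \ref{lemma:Conjugate} allows us to replace $k$ by a finite extension over which $\cH$ is linear, and to assume that $\bar\cH$ is connected. Theorem \ref{theorem:vR} for $\bar\cH$ then shows that Proposition \ref{proposition:Tube} or Proposition \ref{proposition:Curve} applies.

Conversely, the categories in (2) are 1-Calabi-Yau by Serre duality, since $\omega_C$ is trivial and the reduced trace identifies $\cB$ with its dual as a bimodule. If $\cB$ is the constant algebra $\Delta$ on an elliptic curve over the centre of $\Delta$, the modules supported at the origin form the Serre subcategory $\Modfd\Delta[[t]]$, which is thus 1-Calabi-Yau too. In both cases one may take $\cD=\cC$.
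\end{proof}

\begin{remark}
One cannot replace ``admissible'' by ``thick''. The perfect complexes on a nodal plane cubic $Z$ form a thick 1-Calabi-Yau subcategory of $\Db\coh Z$. Since $Z$ is singular, this subcategory has no bounded $t$-structure \cite{Neeman}.

The bound $d\le1$ in Theorem \ref{theorem:Heart} is also optimal. A non-zero object $X$ of a $d$-Calabi-Yau category has $\Hom(X,X[d])\neq0$, so for $d\ge2$ it cannot lie in the heart of a split $t$-structure.
\end{remark}

\subsection{Subcategories of derived categories of varieties}
An object $G$ of a triangulated category is a \emph{strong generator} if, for some fixed $m$, every object is a summand of an iterated extension of $m$ finite direct sums of shifts of $G$. We use two results of Bondal and Van den Bergh.
\begin{enumerate}
\item[(a)] If $\cT$ is Ext-finite, has split idempotents and has a strong generator, then every cohomological functor $H$ on $\cT$ with $\sum_i\dim H(Y[i])<\infty$ for all $Y$ is representable \cite[Theorem 1.3]{BVdB}.
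\item[(b)] If $X$ is a smooth variety, then $\Db\coh X$ has a strong generator \cite[Theorem 3.1.4]{BVdB}.
\end{enumerate}

\begin{corollary}\label{corollary:Strong}
Let $k$ be perfect, and let $\cC$ be a connected 1-Calabi-Yau category with split idempotents and a strong generator. Then $\cC$ is as in Theorem \ref{theorem:Main}(2) if and only if it is a triangulated subcategory of an Ext-finite triangulated category with a bounded $t$-structure.
\end{corollary}

\begin{proof}
The condition is clearly necessary. Suppose that it holds. Applying (a) to $\cC$ and to its opposite shows that the inclusion has both adjoints, so Theorem \ref{theorem:Main} applies.

It remains to see that $\Db\Modfd\Delta[[t]]$ has no strong generator. The cohomology of any object $G$ is killed by some $t^n$. Then $t^{nm}$ kills the cohomology of every object built from $G$ in $m$ steps as above, but it does not kill $\Delta[[t]]/(t^{nm+1})$.
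\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:Intro}]
By Theorem \ref{theorem:Heart} we have $d\ge0$. If $d=0$, then $\cC\simeq\Db\cH$ with $\cH$ connected and semisimple, so $\cH\simeq\Modfd k$. Let $d=1$. The category $\Db\coh X$ is Ext-finite and has a strong generator $G$ by (b). Then $RG$ is a strong generator of $\cC$. Corollary \ref{corollary:Strong} and the last statement of Theorem \ref{theorem:Main} finish the proof.
\end{proof}

Over a perfect field, the same argument shows that every connected admissible 1-Calabi-Yau subcategory of $\Db\coh X$, with $X$ smooth and proper, is of the form $\Db\coh(C,\cB)$.

\begin{remark}\label{remark:Open}
We do not know whether every connected smooth proper 1-Calabi-Yau dg category is of this form. By Corollary \ref{corollary:Strong}, a counterexample could not be embedded in the derived category of any smooth projective variety. It would thus be a smooth proper noncommutative scheme without a geometric realization, whose existence Orlov asks about in \cite{Orlov}.
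\end{remark}

\end{document}
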